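\documentclass[a4paper]{amsart}

\usepackage{amssymb, enumitem}
\usepackage{hyperref}

\newcommand{\ca}{$C^*$-algebra}
\newcommand{\RR}{{\mathbb{R}}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tdim}{tdim}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}

\theoremstyle{definition}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}

\numberwithin{equation}{section}

\title[The Global Glimm Property in transfinite dimension]{The Global Glimm Property for C*-algebras of finite or transfinite topological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L05; Secondary 46L55, 46L85, 54F45.}
\keywords{$C^*$-algebras, Global Glimm Property, nowhere scattered, primitive ideal space, dimension theory}

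\begin{document}

\begin{abstract}
We prove that a nowhere scattered \ca{} has the Global Glimm Property whenever its primitive ideal space has finite, or merely transfinite, topological dimension.
No separation axiom, separability or exactness is assumed.
The same holds for Hausdorff primitive ideal spaces with property~C and, with no restriction on dimension, for crossed products by free actions of exact groups.
A unital \ca{} of topological dimension $n$ contains a full square-zero element as soon as its irreducible representations have dimension at least $3n+3$.

As a consequence, weakly purely infinite \ca{s} of transfinite topological dimension are strongly purely infinite.
\end{abstract}

\maketitle

\section{Introduction}

The Global Glimm Problem compares two ways of saying that a \ca{} is nowhere of type~I.
It grew out of the question of Kirchberg and R{\o}rdam whether weakly purely infinite \ca{s} are purely infinite \cite[Question~9.5]{KR02}.
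These are Problems~LXXIII and~LXXII in \cite{STW25}, and \cite{Vil25} is a recent survey.

The weaker of the two conditions, \emph{nowhere scatteredness} \cite{TV24}, requires every irreducible representation of every hereditary sub-\ca{} of $A$ to be infinite-dimensional.
The stronger one, the \emph{Global Glimm Property}, requires that for all $a\in A_+$ and $\varepsilon>0$, some $r\in\overline{aAa}$ satisfies $r^2=0$ and generates an ideal containing $(a-\varepsilon)_+$; see \cite[Theorem~3.6]{TV23} for equivalent forms.
The problem is whether the first condition implies the second.

The implication is known for real rank zero \cite{ER06}, for stable rank one \cite{APRT22}, for separable algebras of finite nuclear dimension \cite{OAI26b}, and for exact, weakly purely infinite algebras \cite{OAI26a}.
Two further results use only the topology of the primitive ideal space $\Prim(A)$.
Blanchard and Kirchberg \cite{BK04} treat the case that $\Prim(A)$ is Hausdorff and finite-dimensional.
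Ng, Thiel and Vilalta \cite{NTV26} treat the case of topological dimension zero, meaning that $\Prim(A)$ has a basis of compact, open sets.
Neither result contains the other, and neither applies to general non-Hausdorff spaces of dimension one.

We remove the separation axiom from the first result and the restriction to dimension zero from the second.
For a topological space $X$, set $\tdim(X)=-1$ if $X$ is empty.
For an ordinal $\alpha$, write $\tdim(X)\leq\alpha$ if for every point $t\in X$ and every open set $O$ containing $t$ there are an open set $V$ and a compact set $K$ with
\[
t\in V\subseteq K\subseteq O
\quad\text{and}\quad
\tdim(K\setminus V)\leq\beta \text{ for some } \beta<\alpha .
\]
Here $\beta=-1$ is allowed, and compact sets need not be Hausdorff or closed.
If $\tdim(X)\leq\alpha$ for some finite or infinite ordinal $\alpha$, we say that $X$ has \emph{transfinite topological dimension}.

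The condition $\tdim(\Prim(A))\leq 0$ is precisely topological dimension zero in the sense of Brown and Pedersen \cite{BP09}.
In a locally compact Hausdorff space one may take $K=\overline{V}$, so there $\tdim$ is at most the classical small transfinite inductive dimension \cite{Eng95}.

\begin{thmIntro}[\ref{thm:GGP}]
\label{thm:A}
Let $A$ be a \ca{} such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Prim(A)$ has transfinite topological dimension, or
\item $\Prim(A)$ is Hausdorff and its compact subsets have property~C.
\end{enumerate}
If $A$ is nowhere scattered, then it has the Global Glimm Property.
\end{thmIntro}

Property~C is recalled before Proposition~\ref{prp:C}.
It holds for all finite-dimensional compact Hausdorff spaces and for many infinite-dimensional ones \cite{AG78,Eng95}.
Thus Theorem~\ref{thm:A} contains the main results of both \cite{BK04} and \cite{NTV26}.
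It also covers spaces with no Hausdorff or zero-dimensional part at all, such as the one belonging to the ideal lattice $[0,1]$ (Remark~\ref{rmk:Exas}).
The hypothesis only has to be checked along a composition series (Corollary~\ref{cor:Series}).

In a second form of the problem, nothing is assumed about hereditary subalgebras: one asks if a unital \ca{} without finite-dimensional representations contains a full square-zero element; see \cite[Question~1.2]{ER06} and \cite[Section~5]{APRT22}.
In finite dimension we answer this with an explicit bound.

\begin{thmIntro}[\ref{thm:Halving}]
\label{thm:B}
Let $A$ be a unital \ca{} with $\tdim(\Prim(A))\leq n<\infty$.
If all irreducible representations of $A$ have dimension at least $3n+3$, then $A$ contains a full square-zero element.
\end{thmIntro}

For crossed products, the group can take over the role of the dimension hypothesis.

\begin{thmIntro}[\ref{thm:CrProd}]
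\label{thm:C}
Let a countable, exact group $G$ act freely on a locally compact Hausdorff space $X$.
Then $C_0(X)\rtimes_r G$ has the Global Glimm Property if and only if it is nowhere scattered, if and only if every point of $X$ is recurrent.
\end{thmIntro}

Theorem~\ref{thm:A} answers the question of Kirchberg and R{\o}rdam positively under~(i) or~(ii), without exactness (Corollary~\ref{cor:PI}).
We do not settle that question for arbitrary nonexact algebras.
Theorem~\ref{thm:A} also says nothing when, for instance, $\Prim(A)$ is the Hilbert cube.

\medskip

The proofs avoid Cuntz semigroups.
The main step is a general position result (Proposition~\ref{prp:Dim}): any element can be made nonzero on a given compact subset of $\Prim(A)$ by a small perturbation from a prescribed corner.
Proposition~\ref{prp:Criterion} then turns such perturbations into square-zero elements.
A passage of this kind, by successive coupling steps, is used in \cite{OAI26a}, where the perturbations come from exactness and weak pure infiniteness.
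The induction over boundaries goes back to Menger and Urysohn, and it has an algebraic counterpart in the proofs of Serre's splitting theorem for non-Noetherian rings \cite{Hei84,CLQ04}.
The argument for property~C is a linear version of Uspenskij's selection theorem \cite{Usp98}.

\section{The proofs}

Ideals are closed and two-sided.
For $x\in A$ and $P\in\Prim(A)$, let $\|x\|_P$ be the norm of $x$ in $A/P$.
For an element or a subset $S$ of $A$, let $\supp(S)$ be the open set of those primitive ideals that do not contain $S$.
Recall from \cite[Section~3.3]{Dix77} that $P\mapsto\|x\|_P$ is lower semicontinuous, that $\{P:\|x\|_P\geq\varepsilon\}$ is compact for $\varepsilon>0$, and that every point of $\Prim(A)$ has a neighborhood basis of compact sets.
By lower semicontinuity,
\begin{equation}
\label{eq:Stable}
\inf_{P\in K}\|x\|_P>0 \quad\text{whenever } K\subseteq\supp(x) \text{ is compact}.
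\end{equation}
In particular, the condition $K\subseteq\supp(x)$ survives small perturbations of $x$.

Let $B\subseteq A$ be a hereditary sub-\ca{}, and let $\pi$ be an irreducible representation of $A$ on $H$ with kernel $P$.
Set $H_B:=\overline{\pi(B)H}$.
If $H_B\neq0$, then $B$ acts irreducibly on it.
The number
\[
\rk_P(B):=\dim H_B\in\{0,1,2,\ldots,\infty\}
\]
depends only on $P$.
Since $\supp(B)$ is homeomorphic to $\Prim(B)$, the sets $\{P:\rk_P(B)\geq m\}$ are open for finite $m$ by \cite[3.6.3]{Dix77}.
Note that $A$ is nowhere scattered if and only if all these ranks are $0$ or $\infty$.

Given a self-adjoint $h\in B$ and $\tau\in\RR$, we define hereditary sub-\ca{s} of $B$ by
\[
B_{h>\tau}:=\overline{(h-\tau)_+B(h-\tau)_+},
\qquad
B_{h<\tau}:=\overline{(\tau-h)_+B(\tau-h)_+}.
\]
Their ranks at $P$ are the dimensions of the spectral subspaces of $\pi(h)|_{H_B}$ for $(\tau,\infty)$ and $(-\infty,\tau)$.
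For hereditary sub-\ca{s} $B$ and $C$, the \emph{corner} $[BAC]$ is the closed linear span of $BAC$.

\begin{lma}
\label{lma:Split}
Let $B\subseteq A$ be hereditary, and let $j,k\geq0$ be integers with $\rk_P(B)\geq j+k$.
Then there are $e,f\in B_+$ with $ef=0$, and hereditary sub-\ca{s} $B',B''\subseteq B$, such that $e$ acts as a unit on $B'$, $f$ acts as a unit on $B''$, $\rk_P(B')\geq j$ and $\rk_P(B'')\geq k$.
\end{lma}
\begin{proof}
Kadison's transitivity theorem gives a self-adjoint $g\in B$ such that $\pi(g)$ equals $1$ on a $j$-dimensional subspace of $H_B$ and $-1$ on an orthogonal $k$-dimensional subspace.
With $\varphi(t):=\min\{1,\max\{0,2t\}\}$, take $e:=\varphi(g)$, $f:=\varphi(-g)$, $B':=B_{g>1/2}$ and $B'':=B_{g<-1/2}$.
\end{proof}

Note that $eB''=0=fB'$ in this situation.

\begin{dfn}
A linear subspace $E\subseteq A$ is \emph{ample over} a compact set $K\subseteq\Prim(A)$ if for all $x\in A$ and $\varepsilon>0$ there is $y\in E$ with
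\[
\|y\|<\varepsilon \quad\text{and}\quad K\subseteq\supp(x+y).
\]
It is \emph{ample near} $P$ if it is ample over some compact neighborhood of $P$.

Given an integer $m\geq1$, we say that $A$ has \emph{ample corners of rank $m$} if $[BAC]$ is ample near $P$ whenever $B,C\subseteq A$ are hereditary, $\rk_P(B)\geq m$ and $\rk_P(C)\geq1$.
Taking adjoints, $[CAB]$ is then ample near $P$ as well.
\end{dfn}

\begin{lma}
\label{lma:Union}
If $E_i$ is ample over $K_i$ for $i=1,\ldots,l$, then $E_1+\ldots+E_l$ is ample over every compact subset of $K_1\cup\ldots\cup K_l$.
\end{lma}
\begin{proof}
Given $x$ and $\varepsilon$, successively choose $y_i\in E_i$ with $\|y_i\|<\varepsilon/l$ and $K_i\subseteq\supp(x+y_1+\ldots+y_i)$.
By \eqref{eq:Stable}, we can take $y_i$ so small that $K_1,\ldots,K_{i-1}$ remain in the support.
\end{proof}

\begin{prp}
\label{prp:Criterion}
Assume that $A$ has ample corners of rank $m$.
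Let $B\subseteq A$ be hereditary, and let $K\subseteq\Prim(A)$ be compact with $\rk_P(B)\geq3m$ for all $P\in K$.
Then there is $r\in B$ with $r^2=0$ and $K\subseteq\supp(r)$.
\end{prp}
\begin{proof}
For $P\in K$, we let $\pi$ denote an irreducible representation with kernel $P$.

\textbf{Claim.}
\emph{Let $h\in B$ be self-adjoint and $T\subseteq\RR$.
Assume that for each $P\in K$ there is $\tau\in T$ such that $\rk_P(B_{h>\tau})$ and $\rk_P(B_{h<\tau})$ are both nonzero and one of them is at least $m$.
Then there is a nilpotent $x\in B$ with $K\subseteq\supp(x)$.
If $T$ has $l$ elements, then $x^{l+1}=0$.}

To prove this, set $E_\tau:=[B_{h>\tau}AB_{h<\tau}]\subseteq B$.
Near each $P\in K$, some $E_\tau$ with $\tau\in T$ is ample.
By compactness and Lemma~\ref{lma:Union}, there are a finite set $T_0\subseteq T$ and $x\in\sum_{\tau\in T_0}E_\tau$ with $K\subseteq\supp(x)$.
We have $E_\sigma E_\tau=0$ whenever $\sigma\leq\tau$.
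Hence a product $E_{\tau_1}\cdots E_{\tau_k}$ vanishes unless $\tau_1>\ldots>\tau_k$, and so $x^{|T_0|+1}=0$.
This proves the claim.

Observe that the assumption of the claim holds at $P$ if $T$ contains numbers $\sigma<\tau$ lying strictly between the minimum and the maximum of the spectrum of $\pi(h)|_{H_B}$.
Indeed, the spectral subspaces for $(\sigma,\infty)$ and $(-\infty,\tau)$ together span $H_B$, so one of them has dimension at least $m$.

\emph{Step 1: a nowhere scalar element.}
Apply Lemma~\ref{lma:Split} with $j=m$ and $k=1$ at each point of $K$.
By assumption and compactness, we obtain compact sets $N_1,\ldots,N_l$ covering $K$, and $e_i,f_i,B_i',B_i''$ as in that lemma, such that $[B_i'AB_i'']$ is ample over $N_i$.
Set $h_0:=0$.
Given $h_{i-1}$, choose $y_i\in[B_i'AB_i'']$ with $N_i\subseteq\supp(e_ih_{i-1}f_i+y_i)$, and set $h_i:=h_{i-1}+y_i+y_i^*\in B$.
Since $e_iy_if_i=y_i$ and $e_iy_i^*=0$, we get $N_i\subseteq\supp(e_ih_if_i)$.
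Choosing each $y_i$ small enough, \eqref{eq:Stable} ensures that $h:=h_l$ satisfies $N_i\subseteq\supp(e_ihf_i)$ for every $i$.
As $e_if_i=0$, the operator $\pi(h)|_{H_B}$ is not scalar for any $P\in K$.

\emph{Step 2: a nilpotent element.}
By the observation, the claim applies to $h$ with $T=\RR$.
We obtain a nilpotent $x_1\in B$ with $K\subseteq\supp(x_1)$.

\emph{Step 3: a cube-zero element.}
If an operator $S$ satisfies $S^*S\geq SS^*$, then $\ker S\subseteq\ker S^*$, and therefore $\ker S^2=\ker S$.
Such an operator is nilpotent only if it is zero.
Applying this to $\pi(x_1)$ and to its adjoint, we see that $h':=x_1^*x_1-x_1x_1^*$ satisfies $K\subseteq\supp(h'_+)\cap\supp(h'_-)$.
By \eqref{eq:Stable} there is $\delta>0$ with $\|h'_\pm\|_P>\delta$ for all $P\in K$.
By the observation, the claim applies to $h'$ with $T=\{-\delta,\delta\}$.
We obtain $x_2\in B$ with $x_2^3=0$ and $K\subseteq\supp(x_2)$.

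\emph{Step 4: a square-zero element.}
Set $h'':=x_2^*x_2$, and choose $\eta>0$ with $\|h''\|_P>\eta$ for all $P\in K$.
Let $P\in K$.
Then $\rk_P(B_{h''>\eta})\geq1$.
Since $x_2^3=0$ and $\dim H_B\geq3m$, the kernel of $\pi(x_2)|_{H_B}$ has dimension at least $m$, whence $\rk_P(B_{h''<\eta})\geq m$.
The claim, applied to $h''$ with $T=\{\eta\}$, gives the desired $r$.
\end{proof}

We now come to the general position result.
Its proof splits a corner into two independent parts.
The first part removes all zeros except those near a boundary of smaller dimension, and the second part deals with that boundary by induction.
As the boundaries need not be locally closed, the induction runs over arbitrary subspaces of $\Prim(A)$ rather than over ideal-quotients.

\begin{prp}
\label{prp:Dim}
Let $X\subseteq\Prim(A)$ be a subspace with $\tdim(X)\leq\alpha$, let $B,C\subseteq A$ be hereditary, and let $K\subseteq X\cap\supp(B)\cap\supp(C)$ be compact.
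Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $A$ is nowhere scattered, or
\item $\alpha$ is finite and $\rk_P(B)\geq\alpha+1$ for all $P\in K$.
\end{enumerate}
Then $[BAC]$ is ample over $K$.
\end{prp}
\begin{proof}
We use induction on $\alpha$.
For $\alpha=-1$ the set $K$ is empty, so let $\alpha\geq0$.
By Lemma~\ref{lma:Union}, it is enough to find for each $P\in K$ a compact neighborhood $N$ of $P$ in $X$ over which $[BAC]$ is ample.

Set $k:=1$ in case~(a) and $k:=\alpha$ in case~(b).
Lemma~\ref{lma:Split} gives $e,f,B',B''$ with $\rk_P(B')\geq1$ and $\rk_P(B'')\geq k$.
Since $P$ is prime, there are contractions $b\in B'$, $w\in A$ and $c\in C$ such that $z:=bwc\notin P$.
The set
\[
U:=\{Q\in\supp(z):\rk_Q(B'')\geq k\}
\]
is an open neighborhood of $P$ contained in $\supp(C)$.
Let $N\subseteq U\cap X$ be a compact neighborhood of $P$ in $X$.

Now let $x\in A$ and $\varepsilon>0$, and set $\delta:=\varepsilon/2$.
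The compact set $Z:=N\setminus\supp(ex)$ is contained in the open set
\[
O:=U\cap\supp(ex+\delta z).
\]
Using that $\tdim(X)\leq\alpha$, we find finitely many open subsets $V_i\subseteq O$ of $\Prim(A)$ that cover $Z$, and compact sets $K_i$ with
\[
V_i\cap X\subseteq K_i\subseteq O\cap X,
\]
such that each compact set $M_i:=K_i\setminus V_i$ satisfies $\tdim(M_i)\leq\beta_i$ for some $\beta_i<\alpha$.
Set $V:=\bigcup_iV_i$ and $M:=\bigcup_iM_i$.

\emph{The boundary.}
Since $M_i\subseteq U$, the induction hypothesis applies to the subspace $M_i$ and to $B''$ and $C$.
(In case~(b), note that $k\geq\beta_i+1$.)
By Lemma~\ref{lma:Union}, $[B''AC]$ is ample over $M$.
Choose $y''\in[B''AC]$ with $\|y''\|<\delta$ and
\[
M\subseteq W:=\supp(fx+y'').
\]

\emph{The interior.}
The set $L:=\bigl(\bigcup_iK_i\bigr)\setminus W$ is compact.
It lies in $V$, because $M\subseteq W$.
Let $I$ be the ideal with $\supp(I)=V$.
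Each $Q\in L$ is a prime ideal containing neither $I$ nor $ex+\delta z$, so it does not contain $(ex+\delta z)I$.
By compactness and lower semicontinuity, there are $v_1,\ldots,v_l\in I$ and $\eta>0$ with
\[
\max_j\|(ex+\delta z)v_j\|_Q>\eta\quad\text{for all }Q\in L.
\]
Using an approximate unit of $I$, choose a contraction $u\in I$ with $\|ucv_j-cv_j\|<\eta/\delta$ for all $j$, and set
\[
y':=\delta\,bwuc\in[B'AC]\cap I.
\]
Then $\|y'\|\leq\delta$ and $\|(y'-\delta z)v_j\|<\eta$ for all $j$.
Hence $L\subseteq\supp(ex+y')$.

\emph{Conclusion.}
The element $y:=y'+y''\in[BAC]$ satisfies $\|y\|<\varepsilon$, and
\[
e(x+y)=ex+y',\qquad f(x+y)=fx+y''.
\]
Let $Q\in N$.
If $Q\in W$, then $f(x+y)\notin Q$.
If $Q\in V\setminus W$, then $Q$ lies in some $V_i\cap X\subseteq K_i$, so $Q\in L$ and $e(x+y)\notin Q$.
If $Q\notin V$, then $y'\in I\subseteq Q$, while $ex\notin Q$ because $Z\subseteq V$; again $e(x+y)\notin Q$.
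Thus $N\subseteq\supp(x+y)$.
\end{proof}

A compact Hausdorff space $K$ has \emph{property~C} if for every sequence $(\mathcal{U}_n)_{n\geq1}$ of open covers there are families $\mathcal{V}_n$ of pairwise disjoint open sets such that each member of $\mathcal{V}_n$ lies in a member of $\mathcal{U}_n$, and $\bigcup_n\mathcal{V}_n$ covers $K$; see \cite{AG78}.

\begin{prp}
\label{prp:C}
Let $A$ be nowhere scattered with $\Prim(A)$ Hausdorff, let $B,C\subseteq A$ be hereditary, and let $K\subseteq\supp(B)\cap\supp(C)$ be a compact set with property~C.
Then $E:=[BAC]$ is ample over $K$.
\end{prp}
\begin{proof}
For $P\in K$, the image of $E$ in $A/P$ is infinite-dimensional.
Indeed, if $\pi$ is irreducible with kernel $P$ and $0\neq\xi\in H_C$, then $\pi(E)\xi$ is dense in the infinite-dimensional space $H_B$.

Let $x\in A$ and $\varepsilon>0$.
Set $S_0:=\{x\}$ and $\varepsilon_1:=\varepsilon/3$.
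For $n\geq1$ we construct a finite open cover $\mathcal{U}_n$ of $K$, elements $y_{n,U}\in E$ of norm at most $\varepsilon_n$ for $U\in\mathcal{U}_n$, and a number $\varepsilon_{n+1}\in(0,\varepsilon_n/2]$, such that
\begin{equation}
\label{eq:C}
\|s+y_{n,U}\|_Q>2\varepsilon_{n+1}
\quad\text{for all }s\in S_{n-1}\text{ and }Q\in U\in\mathcal{U}_n.
\end{equation}
We then set
\[
S_n:=\{s+ty_{n,U}:s\in S_{n-1},\ t\in[0,1],\ U\in\mathcal{U}_n\},
\]
which is a compact subset of a finite-dimensional subspace of $A$.

To carry out step $n$, let $P\in K$.
Choose $y\in E$ with $\|y\|\leq\varepsilon_n$ whose image in $A/P$ lies outside the span of the image of $S_{n-1}$.
Since $S_{n-1}$ is compact, the function $Q\mapsto\min_{s\in S_{n-1}}\|s+y\|_Q$ is lower semicontinuous.
It is positive at $P$, hence bounded away from zero near $P$.
Passing to a finite subcover and taking $\varepsilon_{n+1}$ small, we obtain \eqref{eq:C}.

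Let $(\mathcal{V}_n)_n$ be as in the definition of property~C.
By compactness we may assume that each $\mathcal{V}_n$ is finite and that almost all are empty.
For $V\in\mathcal{V}_n$, pick $U(n,V)\in\mathcal{U}_n$ containing $V$.
Choose continuous functions $g_{n,V}\colon K\to[0,1]$ vanishing outside $V$ such that at every point of $K$ at least one of them equals $1$.
Extend them to continuous functions $\Prim(A)\to[0,1]$.
Dividing $g_{n,V}$ by $\max\{1,\sum_{V'\in\mathcal{V}_n}g_{n,V'}\}$, which changes nothing on $K$, we arrange that $\sum_{V\in\mathcal{V}_n}g_{n,V}\leq1$.
By the Dauns--Hofmann theorem these functions act as central multipliers of $A$, and they leave $E$ invariant.
Set
\[
y_n:=\sum_{V\in\mathcal{V}_n}g_{n,V}\,y_{n,U(n,V)}\in E,
\qquad
y:=\sum_ny_n.
\]
Then $\|y_n\|\leq\varepsilon_n$, and so $\|y\|<\varepsilon$.

Given $Q\in K$, choose $n$ and $V\in\mathcal{V}_n$ with $g_{n,V}(Q)=1$.
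Each family $\mathcal{V}_k$ is disjoint.
Hence, modulo $Q$, the element $x+y_1+\ldots+y_{n-1}$ agrees with an element of $S_{n-1}$, and $y_n$ agrees with $y_{n,U(n,V)}$.
Since $\sum_{k>n}\|y_k\|\leq2\varepsilon_{n+1}$, it follows from \eqref{eq:C} that $x+y\notin Q$.
\end{proof}

\begin{lma}
\label{lma:GGP}
A nowhere scattered \ca{} with ample corners of some rank has the Global Glimm Property.
\end{lma}
\begin{proof}
Let $a\in A_+$ and $\varepsilon>0$.
The algebra $B:=\overline{aAa}$ has infinite rank at every point of the compact set $K:=\{P:\|a\|_P\geq\varepsilon\}$.
Proposition~\ref{prp:Criterion} gives $r\in B$ with $r^2=0$ and $K\subseteq\supp(r)$.
Every primitive ideal containing $r$ lies outside $K$ and therefore contains $(a-\varepsilon)_+$.
Thus $(a-\varepsilon)_+$ belongs to the ideal generated by $r$.
\end{proof}

\begin{thm}
\label{thm:GGP}
Let $A$ be a \ca{} such that
\begin{enumerate}[label=\textup{(\roman*)}]
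\item $\Prim(A)$ has transfinite topological dimension, or
\item $\Prim(A)$ is Hausdorff and its compact subsets have property~C.
\end{enumerate}
If $A$ is nowhere scattered, then it has the Global Glimm Property.
\end{thm}
\begin{proof}
Let $B,C\subseteq A$ be hereditary and $P\in\supp(B)\cap\supp(C)$.
Choose a compact neighborhood $K$ of $P$ inside this open set.
Then $[BAC]$ is ample over $K$, by Proposition~\ref{prp:Dim}(a) with $X=\Prim(A)$ in case~(i), and by Proposition~\ref{prp:C} in case~(ii).
So $A$ has ample corners of rank one, and Lemma~\ref{lma:GGP} applies.
\end{proof}

\begin{thm}
\label{thm:Halving}
Let $A$ be a \ca{} with $\tdim(\Prim(A))\leq n<\infty$ whose irreducible representations all have dimension at least $3n+3$.
Then every compact subset of $\Prim(A)$ lies in the support of a square-zero element.
If $A$ is unital, it contains a full square-zero element.
\end{thm}
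\begin{proof}
Let $B,C\subseteq A$ be hereditary with $\rk_P(B)\geq n+1$ and $\rk_P(C)\geq1$.
These inequalities hold on an open set, hence on a compact neighborhood of $P$.
By Proposition~\ref{prp:Dim}(b), $A$ has ample corners of rank $n+1$.
Now apply Proposition~\ref{prp:Criterion} with $B=A$.
If $A$ is unital, we can take $K=\Prim(A)$.
\end{proof}

We turn to consequences of Theorem~\ref{thm:GGP}.

\begin{cor}
\label{cor:Series}
Let $A$ be a nowhere scattered \ca{}.
Assume that every nonzero quotient of $A$ has a nonzero ideal satisfying \textup{(i)} or \textup{(ii)} of Theorem~\ref{thm:GGP}.
Then $A$ has the Global Glimm Property.
\end{cor}
\begin{proof}
By \cite[Theorem~7.7]{TV23}, $A$ has a largest ideal $I$ with the Global Glimm Property.
Suppose that $I\neq A$, and choose a nonzero ideal $J/I$ of $A/I$ satisfying~(i) or~(ii).
It is nowhere scattered, so it has the Global Glimm Property by Theorem~\ref{thm:GGP}.
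This property passes to extensions by \cite[Theorem~3.10]{TV23}.
Hence $J$ has it, contrary to the choice of $I$.
\end{proof}

\begin{cor}
\label{cor:PI}
Let $A$ be a weakly purely infinite \ca{}.
Assume that every nonzero quotient of $A$ has a nonzero ideal satisfying \textup{(i)} or \textup{(ii)} of Theorem~\ref{thm:GGP}.
Then $A$ is strongly purely infinite.
This applies in particular if $A$ itself satisfies \textup{(i)} or \textup{(ii)}.
\end{cor}
\begin{proof}
Weakly purely infinite \ca{s} are nowhere scattered \cite[Example~3.3]{TV24}.
So $A$ has the Global Glimm Property, by Corollary~\ref{cor:Series} or, in the particular case, directly by Theorem~\ref{thm:GGP}.
A weakly purely infinite \ca{} with this property is purely infinite \cite[Proposition~4.15]{KR02}, and every purely infinite \ca{} is strongly purely infinite \cite{OAI26a}.
\end{proof}

In topological dimension zero, the implication from weak to ordinary pure infiniteness is due to Elliott and Rouzbehani \cite{ER23}.

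Our last application concerns crossed products.
For an action of a discrete group $G$ on a space $X$, a point $t\in X$ is \emph{recurrent} if $\{g\in G:gt\in W\}$ is infinite for every neighborhood $W$ of $t$.
The reduction to functions on $X$ in the proof below is the usual cut-down argument for free actions; compare \cite{RS12}.

\begin{thm}
\label{thm:CrProd}
Let a countable, exact group $G$ act freely on a locally compact Hausdorff space $X$, and set $A:=C_0(X)\rtimes_rG$.
The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $A$ has the Global Glimm Property;
\item $A$ is nowhere scattered;
\item every point of $X$ is recurrent.
\end{enumerate}
\end{thm}
\begin{proof}
The implication from~(1) to~(2) holds for all \ca{s}.
If $t$ is not recurrent, then by freeness there is $f\in C_c(X)_+$ with $f(t)=1$ and $f(gt)=0$ for $g\neq1$.
In the regular representation on $\ell^2(G)$ associated to $t$, the function $f$ acts as a rank-one projection, so $\overline{fAf}$ has a character.
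Thus~(2) implies~(3).

Assume~(3).
Let $u_g$ be the canonical unitaries, $\Phi\colon A\to C_0(X)$ the canonical expectation, and $\Phi(xu_g^*)$ the Fourier coefficients of $x\in A$.
Since $G$ is exact and acts freely, every $P\in\Prim(A)$ is the kernel of the restriction map $A\to C_0(X_P)\rtimes_rG$ for a closed, invariant set $X_P\subseteq X$; see \cite{Sie10}.
Thus $x\in P$ if and only if all Fourier coefficients of $x$ vanish on $X_P$.
For positive $x$, it is enough that $\Phi(x)$ vanishes on $X_P$.

\emph{Step 1: reduction to functions.}
Let $B,C\subseteq A$ be hereditary and $P\in\supp(B)\cap\supp(C)$.
Choose $z\in BAC$ with $z\notin P$, set $d:=z^*z$, and pick $t\in X_P$ with $\lambda:=\Phi(d)(t)>0$.
There is a finite sum $d'=\sum_{g\in F}d_gu_g$ with $1\notin F$ and $\|d-\Phi(d)-d'\|<\lambda/2$.
By freeness, $t$ has an open neighborhood $W'$ on which $\Phi(d)>\lambda/2$ and such that $gW'\cap W'=\emptyset$ for $g\in F$.
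Choose $k\in C_c(W')_+$ with $k^2\Phi(d)\leq1$, with equality on an open neighborhood $W$ of $t$.
Then $kd'k=0$ and $\|k\|^2\leq2/\lambda$.
Hence
\[
q:=1+k(d-\Phi(d))k
\]
is self-adjoint and invertible in the unitization of $A$.

Choose positive contractions $f,f_0\in C_c(W)$ with $ff_0=f_0$ and $f_0(t)\neq0$.
Since $k^2\Phi(d)f=f$, we have $qf=kdkf$.
Therefore
\begin{equation}
\label{eq:Factor}
f=(q^{-1}kz^*)\,z\,(kf),
\qquad
(q^{-1}kz^*)\,(zk\,y\,kd)\,(kq^{-1})=y\quad\text{for }y\in fAf.
\end{equation}

By recurrence and freeness, $f$ is nonzero at infinitely many points of $X_P$.
So $f$ dominates sums of arbitrarily many pairwise orthogonal positive functions not in $P$, and it has infinite rank in every irreducible representation with kernel $P$.
The first identity in \eqref{eq:Factor} now shows that $\rk_P(B)=\infty$.
As $B$ and $P\in\supp(B)$ were arbitrary (take $C=B$), $A$ is nowhere scattered.

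The map $y\mapsto zk\,y\,kd$ is bounded and takes values in $[BAC]$.
By the second identity in \eqref{eq:Factor}, $[BAC]$ is ample over a compact set whenever $fAf$ is: given $x$, perturb $q^{-1}kz^*xkq^{-1}$ by an element of $fAf$.
In view of Lemma~\ref{lma:GGP}, it remains to show that $fAf$ is ample over a compact neighborhood $N\subseteq\supp(f_0)$ of $P$.
Here $\supp(f_0)$ is the support in $\Prim(A)$.

\emph{Step 2: perturbing distant Fourier coefficients.}
Let $x\in A$ and $\varepsilon>0$.
Choose a finite sum $x'=\sum_{g\in F_1}x_gu_g$ with $\|x-x'\|<\varepsilon/2$.
Let $Q\in N$, and pick $s\in X_Q$ with $f_0(s)\neq0$.
By recurrence there is $g\notin F_1$ with $f_0(g^{-1}s)\neq0$, and then $f_0u_gf_0\notin Q$.
By compactness, we obtain a finite set $F_2\subseteq G\setminus F_1$ such that the sets $\supp(f_0u_gf_0)$, for $g\in F_2$, cover $N$.
Set $\delta:=\varepsilon/(2|F_2|)$ and
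\[
y:=f\Bigl(x'-x+\delta\sum_{g\in F_2}u_g\Bigr)f\in fAf.
\]
Then $\|y\|<\varepsilon$ and
\[
f_0(x+y)f_0=f_0x'f_0+\delta\sum_{g\in F_2}f_0u_gf_0.
\]
For $g\in F_2$, the $g$-th Fourier coefficient of this element is that of $\delta f_0u_gf_0$.
So if $x+y\in Q$, then $f_0u_gf_0\in Q$ for all $g\in F_2$, which is impossible for $Q\in N$.
Hence $N\subseteq\supp(x+y)$.
\end{proof}

\begin{rmk}
\label{rmk:Exas}
We give two kinds of non-Hausdorff spaces to which Theorems~\ref{thm:GGP} and~\ref{thm:Halving} apply.

First, $\tdim(\Prim(A))\leq1$ whenever the ideals of $A$ are totally ordered.
Indeed, let $N$ be a compact neighborhood of $P$ inside an open set $O$.
By compactness, $N$ has a largest element $Q$.
The set $K$ of primitive ideals contained in $Q$ is compact and lies in $O$, and $V:=K\setminus\{Q\}$ is open.
If $P\neq Q$, then $P\in V$ and $K\setminus V$ is a point.
If $P=Q$, then $K$ is the interior of $N$, so it is compact and open.
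For the ideal lattice $[0,1]$, which occurs in \cite{Ror04}, no nonzero ideal-quotient has topological dimension zero or a Hausdorff primitive ideal space.
So the results of \cite{BK04,NTV26} do not reach such algebras even through composition series.

Second, let $M$ be an $n$-dimensional manifold and let $\tdim(Y)\leq0$.
Using products of balls with compact, open sets, induction on $n$ gives $\tdim(M\times Y)\leq n$.
Thus our results apply to every \ca{} whose primitive ideal space is homeomorphic to such a product.
\end{rmk}

\end{document}
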